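\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\TV}{\mathrm{TV}}

\title{The Higher Order Oracle Complexity of Log-Concave Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from a density proportional to $e^{-U}$ on $\R^d$, where $U$ is $1$-strongly convex with a known minimizer and its $p$-th derivative is $M$-Lipschitz, $p\ge2$. No bound on the condition number is assumed. Let $A=Md^{(p-1)/2}$. Up to logarithmic factors, $1+A^{2/(3p+1)}$ queries to the first $p$ derivatives of $U$ suffice for any fixed relative accuracy in Wasserstein distance. The same number of rounds of polynomially many queries suffices for high accuracy in total variation. Matching lower bounds are proved for all randomized algorithms, in the range where this number is at most $(d/\log d)^{1/3}$. In particular, under a Lipschitz Hessian both complexities are of order $d^{1/7}$, up to logarithms.
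\end{abstract}

\section{Introduction}

A basic task in Bayesian statistics is to draw a sample from
\[
\pi(dx)\propto e^{-U(x)}\,dx,\qquad x\in\R^d,
\]
when the convex potential $U$ is accessible only through evaluations of $U$ and its derivatives. The cost is usually expressed in terms of $d$ and the condition number $\kappa$, the ratio of the upper and lower bounds on $\nabla^2U$. In optimization, second derivatives remove the dependence on $\kappa$. Suppose that $U$ is $1$-strongly convex, that its Hessian is $M$-Lipschitz, and that its minimizer is within distance $r$ of the starting point. Then the minimizer can be found with about $(Mr)^{2/7}$ Hessian queries \cite{MS,KG}, and the exponent $2/7$ is optimal \cite{ASS}. Samplers that use the Hessian have been analysed since \cite{Dal,DK}, but the guarantees there remain polynomial in $\kappa$. To our knowledge, the optimal complexity of sampling with derivatives of order two or higher has not been determined.

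This article shows that sampling has the same complexity as higher order optimization at distance $r=\sqrt d$, even when the minimizer is given. The algorithm is as follows. Put
\[
W(x)=U(x)-U(0)-|x|^2/2 .
\]
For $R\ge 1$ and $P>0$, let $\T=[-R/2,R/2)^2$ and $\mathcal Q=\{q\in R^{-1}\mathbb Z^2:|q|\le P\}$. Let $E$ be the Euclidean space of $\R^d$-valued trigonometric polynomials
\begin{equation}\label{space}
u(z)=\sum_{q\in\mathcal Q}\hat u(q)e^{2\pi\mathrm iq\cdot z},\quad z\in\R^2,\qquad
\|u\|^2=R^2\sum_{q\in\mathcal Q}e^{\pi|q|^2}|\hat u(q)|^2 .
\end{equation}
Let $z_1,\dots,z_N$ be a square grid in $\T$. The algorithm draws a standard Gaussian vector $Z$ in $E$, minimizes
\begin{equation}\label{FN}
F_N(u)=\frac{R^2}{N}\sum_{j=1}^NW(u(z_j))+\frac12\|u-Z\|^2
\end{equation}
by an optimal tensor method, and returns the value of the minimizer at $z=0$. This value has law close to $\pi$ by a form of the dimensional reduction of Parisi and Sourlas \cite{PS}. Both $R$ and $P$ can be taken polylogarithmic, so $F_N$ inherits the higher order smoothness of $U$ with only a logarithmic loss.

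For the lower bound, we use the fact that a typical sample lies at distance of order $\sqrt d$ from the mode. We construct a potential in which this distance pulls a hidden chain of coordinates away from zero. The chain is at rest at the mode, and an algorithm can uncover only one of its links per round.

Section \ref{main} states the assumptions and the results, and Section \ref{related} compares them with earlier work. Theorems \ref{thmW} and \ref{thmTV} are proved in Section \ref{upper}, and Theorem \ref{thmL} in Section \ref{lower}. Three auxiliary calculations are deferred to the appendices.

We end this section with notation. The Euclidean norm of a vector and the operator norm of a matrix or tensor are both written $|\cdot|$. The letter $z$ denotes a point of $\R^2$ and $x$ a point of $\R^d$. We write $W_2$ for the Wasserstein distance of order two, $\TV(\mu,\nu)=\sup_S|\mu(S)-\nu(S)|$, and $\mathcal L(Y)$ for the law of $Y$. The symbol $\pi$ also denotes the usual numerical constant. Unless stated otherwise, $C,c>0$ depend only on $p$ and may change from line to line.

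\section{Main results}\label{main}

Fix an integer $p\ge2$ and let $U$ be $p$ times continuously differentiable. The assumptions are the following.
\begin{enumerate}[label=\textbf{H\arabic*}]
\item\label{h1} $\nabla^2U(x)\succeq I_d$ for all $x\in\R^d$, and $\nabla U(0)=0$.
\item\label{h2} There is $M>0$ such that $|\nabla^pU(x)-\nabla^pU(y)|\le M|x-y|$ for all $x,y\in\R^d$.
\item\label{h3} There is $B\ge1$ such that $|\nabla^jU(0)|\le B$ for $2\le j\le p$.
\end{enumerate}

\begin{remark}
Assumption \ref{h3} holds for some $B$, and $B$ enters the number of rounds only through its logarithm. A strong convexity constant $m$ is reduced to $1$ by rescaling, which replaces $M$ by $Mm^{-(p+1)/2}$ and $W_2$ by $\sqrt m\,W_2$.
\end{remark}

A query at $x$ returns $U(x),\nabla U(x),\dots,\nabla^pU(x)$. An algorithm may be randomized, and it proceeds in rounds: the queries of a round are chosen before any of them is answered. A sequential algorithm makes one query per round. The parameters are known, and computation between rounds is not counted. For $\eps\in(0,1/2]$, set
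\[
A=Md^{(p-1)/2},\qquad \Gamma=B+M,\qquad \ell=\log(2\Gamma d/\eps).
\]

\begin{theorem}\label{thmW}
Assume \ref{h1}--\ref{h3}. There is an algorithm whose output $Y$ satisfies $W_2(\mathcal L(Y),\pi)\le\eps\sqrt d$ and which, on every execution, uses at most
\begin{equation}\label{rounds}
C\bigl(\ell^{3/2}A^{2/(3p+1)}+\ell\bigr)
\end{equation}
rounds of at most $C\ell^8\eps^{-2}$ queries each.
\end{theorem}

\begin{theorem}\label{thmTV}
Assume \ref{h1}--\ref{h3}. There is an algorithm whose output $Y$ satisfies $\TV(\mathcal L(Y),\pi)\le\eps$ and which uses at most \eqref{rounds} rounds of at most $C\ell^8\Gamma^2d^{p+2}\eps^{-4}$ queries each.
\end{theorem}

\begin{theorem}\label{thmL}
Let $M>0$ and $Q\ge1$. Consider an algorithm with at most $n$ rounds of at most $Q$ queries, where a query may return the derivatives of all orders. Suppose that, for every $C^\infty$ potential satisfying \ref{h1}--\ref{h3} with $B=1$, its output $Y$ satisfies $\TV(\mathcal L(Y),\pi)\le2/5$ or $W_2(\mathcal L(Y),\pi)\le\sqrt d/200$. Then
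\[
n+1\ge c\min\Bigl\{A^{2/(3p+1)},\ \bigl(d/\log(2dQ)\bigr)^{1/3}\Bigr\}.
\]
\end{theorem}

Since $(p-1)/(3p+1)<1/3$, the three theorems give the following.

\begin{corollary}\label{cor}
Fix $M>0$, $B\ge1$ and $\eps\in(0,1/200]$. Over the class \ref{h1}--\ref{h3}, let $n(d)$ be either
\begin{enumerate}[label=(\roman*)]
\item the least total number of queries that guarantees $W_2\le\eps\sqrt d$, or
\item the least number of rounds of at most $d^{p+3}$ queries that guarantees $\TV\le\eps$.
\end{enumerate}
Then, for large $d$ and with constants depending on $p,M,B,\eps$,
\[
c\,d^{\frac{p-1}{3p+1}}\le n(d)\le C\,d^{\frac{p-1}{3p+1}}(\log d)^{10}.
\]
For a Lipschitz Hessian the exponent is $1/7$.
\end{corollary}

\begin{remark}
The dependence on $M$ is also sharp. If $B$ and $Q$ are polynomial in $d$, the upper and lower bounds agree up to logarithms whenever $A^{2/(3p+1)}\le(d/\log d)^{1/3}$. For $p=2$ this is the range $M\le d^{2/3}(\log d)^{-7/6}$, and the complexity is $1+(M\sqrt d)^{2/7}$.
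\end{remark}

\begin{remark}
In total variation we determine the number of rounds, but not the total number of queries. Theorem \ref{thmL} applies to that number, whereas Theorem \ref{thmTV} uses polynomially many queries per round. We also make no claim that the factor $\eps^{-2}$ in Theorem \ref{thmW} is optimal.
\end{remark}

\section{Related work and discussion}\label{related}

{\bf Higher order samplers.} Langevin algorithms that use the Hessian are studied in \cite{Dal,DK}, and higher order dynamics under additional smoothness in \cite{Mou}. These works assume a Lipschitz gradient, and their bounds are polynomial in $\kappa$. Interior point samplers such as \cite{KV} avoid the condition number for targets equipped with suitable barriers. Theorem \ref{thmW} needs neither assumption. The scale $\eps\sqrt d$ for the Wasserstein error is the one used in \cite{SL}.

\smallskip\noindent
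{\bf First order and parallel complexity.} For $\kappa=2$ and a known mode, $d^{o(1)}$ gradient queries suffice in total variation \cite{OAI}, and $\exp(c(\log d)^{1/3})$ are necessary \cite{ZSu}. From a warm start, $\tilde O(\sqrt\kappa\,d^{1/4})$ queries suffice \cite{CCLZ}. With polynomially many queries per round, $\tilde O(\kappa)$ rounds suffice \cite{ACV,ZS}. Under \ref{h1}--\ref{h3} with $p=2$ and $B=1$, the Hessian may be of order $A=M\sqrt d$ at distance $\sqrt d$ from the mode. Substituting this for $\kappa$ gives $A$ rounds, and even a bound $\sqrt\kappa$ would give $A^{1/2}$. Theorems \ref{thmW} and \ref{thmTV} give $A^{2/7}$.

\smallskip\noindent
{\bf Lower bounds.} The hard targets of \cite{Che} are Gaussian, so one Hessian query identifies them. The polynomial round lower bound of \cite{ZWS} concerns exponentially small error. The closest result to Theorem \ref{thmL} is that of Dogariu \cite{Dog}: at fixed $\kappa$ and constant error, order $\log d$ rounds are necessary even when all derivatives are returned. Theorem \ref{thmL} gives a power of $d$ at fixed $M$ and constant error. It is consistent with \cite{OAI} because our hard potentials have condition number of order $n^2$.

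The hidden chain and the convex barrier against large queries come from optimization \cite{Nem,ASS,Bub,Gar}. A smooth chain of successive differences in a random frame is also used in \cite{Sup}. In those works the hidden object is the minimizer. Here the minimizer is known, and the chain is displaced by the entropy of the target.

\smallskip\noindent
{\bf Dimensional reduction.} Sampling a Gaussian by solving a randomly perturbed quadratic problem is a standard device \cite{PY}. Parisi and Sourlas \cite{PS} observed that the solution of a semilinear elliptic equation on $\R^2$, driven by white noise, has a Gibbs law at each point. Rigorous versions are given in \cite{KLP,ADG}. Proposition \ref{reduction} is a variant in which the Green function of the Laplacian is replaced by a Gaussian kernel. This choice is what allows polylogarithmically many frequencies. We give a direct proof, which does not use supersymmetry. The weighted estimates in Section \ref{stab} are of Combes--Thomas type \cite{CT}. The only optimization result we need is that of Kovalev and Gasnikov \cite{KG}, quoted in Section \ref{pfW}.

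\section{Upper bounds}\label{upper}

Throughout this section \ref{h1}--\ref{h3} hold. Let $C_0\ge3$ be a constant depending only on $p$. It is fixed in Section \ref{pfW}, and until then no other constant depends on it. Put
\begin{equation}\label{param}
\Lambda=(C_0\Gamma^2d^p\eps^{-2})^2,\quad\lambda=\log\Lambda,\quad R=\lceil16\lambda^{3/2}\rceil,\quad P=2\lambda^{1/2}.
\end{equation}
With $K=\#\mathcal Q$, we have $\dim E=dK$ and $32\lambda\le K\le C\lambda^4$. Let
\[
D=\lceil C_0PR\sqrt K/\eps\rceil,\qquad N=4D^2,
\]
and let $z_1,\dots,z_N$ be the points of $\frac R{2D}\mathbb Z^2$ in $\T$. Poisson summation gives
\[
R^{-2}\sum_{q\in R^{-1}\mathbb Z^2}e^{-\pi|q|^2}=\sum_{n\in\mathbb Z^2}e^{-\pi R^2|n|^2}\le2 .
\]
Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{sup}
\sup_z|u(z)|\le\sqrt2\,\|u\|,\qquad u\in E .
\end{equation}

\subsection{Moment bounds and truncation}

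The function $W$ is convex and nonnegative, and $W(0)=0$. By Taylor's formula, $|\nabla W(x)|\le C\Gamma(1+|x|^p)$. We use the Moreau envelope
\[
W_\Lambda(x)=\min_y\{W(y)+\Lambda|x-y|^2/2\}
\]
in the analysis only. It is nonnegative, vanishes at $0$, and satisfies $0\preceq\nabla^2W_\Lambda\preceq\Lambda I_d$. It is $C^2$, because the proximal map $(\mathrm{id}+\nabla W/\Lambda)^{-1}$ is $C^1$. Bounding $W(y)$ below by its tangent at $x$ gives
\begin{equation}\label{moreau}
0\le W(x)-W_\Lambda(x)\le\frac{|\nabla W(x)|^2}{2\Lambda}\le\frac{C\Gamma^2(1+|x|^{2p})}{\Lambda}.
\end{equation}
Let $\pi_\Lambda(dx)\propto e^{-|x|^2/2-W_\Lambda(x)}dx$.

\begin{lemma}\label{trunc}
Under $\pi$ and under $\pi_\Lambda$, the moment of $|x|^{2p}$ is at most $Cd^p$. Moreover, $W_2^2(\pi_\Lambda,\pi)\le C\Gamma^2d^p/\Lambda$.
\end{lemma}

\begin{proof}
Since $x\cdot\nabla U(x)\ge|x|^2$, integration by parts gives
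\[
\int|x|^{2j+2}d\pi\le(d+2j)\int|x|^{2j}d\pi ,
\]
and the same holds for $\pi_\Lambda$. This proves the moment bounds. The normalizing constant of $\pi_\Lambda$ is at least that of $e^{-|x|^2/2-W}$, so $\mathrm{KL}(\pi_\Lambda|\pi)\le\int(W-W_\Lambda)\,d\pi_\Lambda$. Now apply \eqref{moreau} and Talagrand's inequality $W_2^2(\cdot,\pi)\le2\,\mathrm{KL}(\cdot|\pi)$, which holds under \ref{h1} \cite{OV}.
\end{proof}

\subsection{Stability bounds}\label{stab}

Let $k(z)=e^{-\pi|z|^2}$ on $\R^2$, and let $S$ denote convolution with $k$. Its Fourier multiplier is $e^{-\pi|q|^2}$. Put
\[
a=\lambda^{-1/2},\qquad\omega(z)=\cosh(az^{(1)})\cosh(az^{(2)}).
\]
Let $L^2_\pm$ be the space of $\R^d$-valued functions that are square integrable with weight $\omega^{\pm1}$, with inner product $\langle\cdot,\cdot\rangle_\pm$. The two spaces are dual under the unweighted pairing. In Appendix \ref{appA} we show that, for either sign,
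\begin{equation}\label{garding}
\|Sv\|_\pm\le2\|v\|_\pm,\qquad\langle v,Sv\rangle_\pm\ge-\frac1{2\Lambda}\|v\|_\pm^2 .
\end{equation}
For $v\in L^2_-$, the function $Sv$ is continuous and $|Sv(z)|\le\|k(\cdot-z)\|_+\|v\|_-$. Note that $\|k\|_+^2=\frac12e^{a^2/(4\pi)}\le1$.

\begin{lemma}\label{stability}
Let $g:\R^2\times\R^d\to\R^d$ be measurable, with $g(z,0)=0$ and
\begin{equation}\label{coco}
|g(z,x)-g(z,y)|^2\le\Lambda\,(g(z,x)-g(z,y))\cdot(x-y).
\end{equation}
For either sign and every $X\in L^2_\pm$, the equation $\phi+Sg(\cdot,\phi)=X$ has a unique solution $\phi\in L^2_\pm$. Solutions $\phi,\phi'$ for inputs $X,X'$ satisfy
\[
\|g(\cdot,\phi)-g(\cdot,\phi')\|_\pm\le2\Lambda\|X-X'\|_\pm,\qquad\|\phi-\phi'\|_\pm\le(1+4\Lambda)\|X-X'\|_\pm .
\]
\end{lemma}

\begin{proof}
Let $v=g(\cdot,\phi)-g(\cdot,\phi')$, so that $\phi-\phi'=X-X'-Sv$. By \eqref{coco} and \eqref{garding},
\[
\Lambda^{-1}\|v\|_\pm^2\le\langle v,X-X'\rangle_\pm-\langle v,Sv\rangle_\pm\le\|v\|_\pm\|X-X'\|_\pm+(2\Lambda)^{-1}\|v\|_\pm^2 .
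\]
This gives both estimates and uniqueness. The estimates also hold with $tg$ in place of $g$, for $t\in[0,1]$. Suppose that the equation with $tg$ has a solution map $\Phi_t$ defined for all inputs, as it does for $t=0$. For $\tau=(4\Lambda(1+4\Lambda))^{-1}$ or smaller, the map $\phi\mapsto\Phi_t(X-\tau Sg(\cdot,\phi))$ is a contraction. Its fixed point solves the equation with $(t+\tau)g$. Finitely many such steps reach $t=1$.
\end{proof}

The gradient of a convex function with $\Lambda$-Lipschitz gradient satisfies \eqref{coco}. So does $g(z,x)=H(z)x$ whenever $0\preceq H\preceq\Lambda I_d$. For continuous $X\in L^2_-$, let $\Phi(X)$ be the continuous solution in $L^2_-$ of
\begin{equation}\label{field}
\phi+S\nabla W_\Lambda(\phi)=X .
\end{equation}
By uniqueness, $\Phi$ commutes with translations. By Lemma \ref{stability},
\begin{equation}\label{point}
|\Phi(X)(0)-\Phi(X')(0)|\le|X(0)-X'(0)|+2\Lambda\|X-X'\|_- ,
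\end{equation}
and a similar bound holds at every other point.

We next differentiate $\Phi$. Put $H(z)=\nabla^2W_\Lambda(\Phi(X)(z))$. For $w\in\R^2$, apply Lemma \ref{stability} to each column to define a continuous $d\times d$ matrix function $G_w\in L^2_+$, and then a matrix-valued measure $m_w$, by
\begin{equation}\label{green}
G_w+S(HG_w)=k(\cdot-w)I_d,\qquad m_w(dz)=I_d\,\delta_w(dz)-H(z)G_w(z)\,dz .
\end{equation}
Thus $Sm_w=G_w$. By Lemma \ref{stability} and the Cauchy--Schwarz inequality, $\int(1+|z|)\,|m_w|(dz)$ has a finite bound that does not depend on $X$ and is locally uniform in $w$. In particular, $G_0$ is bounded uniformly in $X$.

\begin{lemma}\label{deriv}
For continuous $X,h\in L^2_-$ and $w\in\R^2$,
\[
\frac d{dt}\Big|_{t=0}\Phi(X+th)(w)=\int m_w(dz)^\tp h(z).
\]
\end{lemma}

\begin{proof}
The quotient $y_t=(\Phi(X+th)-\Phi(X))/t$ solves $y_t+S(H_ty_t)=h$. Here $H_t(z)$ is the average of $\nabla^2W_\Lambda$ over the segment from $\Phi(X)(z)$ to $\Phi(X+th)(z)$, and $H_t\to H$ boundedly and pointwise. Let $y\in L^2_-$ solve $y+S(Hy)=h$. Then
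\[
(y_t-y)+S(H_t(y_t-y))=S((H-H_t)y).
\]
The right side tends to zero in $L^2_-$ by dominated convergence, so $y_t\to y$ in $L^2_-$ by Lemma \ref{stability}. Hence $y_t(w)\to h(w)-S(Hy)(w)$. Finally, \eqref{green} and the symmetry of $S$ give
\[
S(Hy)(w)=\int\bigl(G_w+S(HG_w)\bigr)^\tp Hy=\int G_w^\tp H\bigl(y+S(Hy)\bigr)=\int G_w^\tp Hh .\qedhere
\]
\end{proof}

\subsection{Dimensional reduction}

Let $\xi$ be an $\R^d$-valued white noise on $\R^2$. Let $\chi(z)=2e^{-2\pi|z|^2}$, so that $\chi*\chi=k$. From now on, $X=\chi*\xi$ and $\phi=\Phi(X)$. The field $X$ is smooth and stationary, has covariance $k(z-z')I_d$, and belongs to $L^2_-$ almost surely.

We write $\mathrm D$ for the Malliavin derivative with respect to $\xi$ and $\mathbb D^{1,2}$ for its domain \cite{Nua}. Let $F,F'\in\mathbb D^{1,2}$, let $e\in\R^2$ be a unit vector, and suppose that $\E\|\partial_e\mathrm DF\|_{L^2}^2<\infty$. Then
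\begin{equation}\label{shift}
\frac d{dt}\Big|_{t=0}\E\bigl[F(\xi(\cdot+te))\,F'(\xi)\bigr]=-\E\langle\partial_e\mathrm DF,\mathrm DF'\rangle_{L^2},
\end{equation}
as shown in Appendix \ref{appB}.

\begin{prop}\label{reduction}
The law of $\phi(0)$ is $\pi_\Lambda$.
\end{prop}

\begin{proof}
By \eqref{point} and stationarity, each $\phi(w)$ is square integrable. It is Lipschitz along Cameron--Martin directions, with a deterministic constant. It therefore belongs to $\mathbb D^{1,2}$, and its Malliavin derivative is its directional derivative \cite[Section 5.11]{Bog}. By Lemma \ref{deriv}, this derivative is $\chi*m_w$. The bound on $m_w$ shows that $\partial_e\chi*m_w$ is bounded in $L^2$.

Fix $f\in C^1_c(\R^d;\R)$ and define the bounded $\R^d$-valued functions
\[
b(w)=\E\bigl[\nabla W_\Lambda(\phi(w))f(\phi(0))\bigr],\qquad\gamma(w)=\E\bigl[H(w)G_0(w)\nabla f(\phi(0))\bigr].
\]
Translating $\xi$ translates $\phi$. So \eqref{shift}, applied to each component of $\nabla W_\Lambda(\phi(w))$, together with the chain rule and $\chi*\chi=k$, gives
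\[
\partial_eb(w)=\E\bigl[H(w)\,\Theta\,\nabla f(\phi(0))\bigr],\qquad\Theta=\iint m_w(dz)^\tp\,\partial_ek(z-z')\,m_0(dz').
\]
Now $\partial_ek(z-z')=-2\pi(e\cdot z-e\cdot z')k(z-z')$, while $Sm_0=G_0$ and $Sm_w=G_w$. Therefore
\begin{align*}
-\frac{\Theta}{2\pi}&=\int(e\cdot z)\,m_w(dz)^\tp G_0(z)-\int(e\cdot z')\,G_w(z')^\tp m_0(dz')\\
&=(e\cdot w)G_0(w)-\int(e\cdot z)\,G_w^\tp HG_0\,dz+\int(e\cdot z)\,G_w^\tp HG_0\,dz\\
&=(e\cdot w)G_0(w).
\end{align*}
It follows that $\frac d{dr}b(re)=-2\pi r\gamma(re)$. Integration by parts along each ray gives
\[
\int_0^\infty re^{-\pi r^2}b(re)\,dr=\frac{b(0)}{2\pi}-\int_0^\infty re^{-\pi r^2}\gamma(re)\,dr .
\]
Integrating over the unit circle, we obtain
\begin{equation}\label{ward}
\int kb=b(0)-\int k\gamma .
\end{equation}
On the other hand, Gaussian integration by parts and \eqref{green} at the origin give
\begin{equation}\label{ibp}
\E[X(0)f(\phi(0))]=\E[G_0(0)\nabla f(\phi(0))]=\E[\nabla f(\phi(0))]-\int k\gamma .
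\end{equation}
By \eqref{field}, $\E[\phi(0)f(\phi(0))]=\E[X(0)f(\phi(0))]-\int kb$. Subtracting \eqref{ward} from \eqref{ibp} thus yields
\[
\E\bigl[\bigl(\phi(0)+\nabla W_\Lambda(\phi(0))\bigr)f(\phi(0))\bigr]=\E[\nabla f(\phi(0))].
\]
Take $f=e^{|x|^2/2+W_\Lambda}f_0$ with $f_0\in C_c^\infty$. The identity then says that the measure $e^{|x|^2/2+W_\Lambda}\mathcal L(\phi(0))$ has zero distributional gradient. It is therefore a multiple of Lebesgue measure.
\end{proof}

\subsection{Discretization}

Define the periodic field
\[
X^R(z)=\int_\T\sum_{n\in\mathbb Z^2}\chi(z-z'+Rn)\,\xi(dz').
\]
Its Fourier coefficients are $R^{-2}e^{-\pi|q|^2/2}\int_\T e^{-2\pi\mathrm iq\cdot z}\xi(dz)$. Let $\Pi$ be the Fourier projection onto $\mathcal Q$. By \eqref{space}, $\Pi X^R$ is a standard Gaussian vector in $E$, so in the analysis we may take $Z=\Pi X^R$. Let $\psi\in E$ minimize
\[
F(u)=\int_\T W_\Lambda(u(z))\,dz+\frac12\|u-Z\|^2 ,
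\]
and let $u_N\in E$ minimize \eqref{FN}. Both are images of $Z$ under proximal maps that fix the origin. Also $F_N(u_N)\le F_N(0)$. Hence
\begin{equation}\label{norms}
\|\psi\|\le\|Z\|,\qquad\|u_N\|\le\|Z\|,\qquad\|u_N-Z\|\le\|Z\| .
\end{equation}

\begin{lemma}\label{periodic}
$\E|\psi(0)-\phi(0)|^2\le Cd/\Lambda$.
\end{lemma}

\begin{proof}
With $v=\nabla W_\Lambda(\psi)$, the optimality condition for $\psi$ is $\psi+\Pi Sv=Z$. Thus $\psi=\Phi(X')$, where $X'=Z+(I-\Pi)Sv$. Since $e^{-\pi P^2/2}\le\Lambda^{-6}$,
\[
\sum_{q\in R^{-1}\mathbb Z^2,\ |q|>P}e^{-\pi|q|^2}\le\Lambda^{-6}\sum_{q\in R^{-1}\mathbb Z^2}e^{-\pi|q|^2/2}\le CR^2\Lambda^{-6}.
\]
This gives $\E|Z(z)-X^R(z)|^2\le Cd\Lambda^{-6}$. By \eqref{sup} and \eqref{norms}, $\sup|v|\le\sqrt2\Lambda\|Z\|$, so it also gives $|(I-\Pi)Sv(z)|\le CR^2\Lambda^{-5}\|Z\|$. As $R^4K\le C\lambda^{10}$, we obtain
\[
\E|X'(z)-X^R(z)|^2\le Cd\Lambda^{-6}\qquad\text{for all }z .
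\]
Next, $\E|X^R(z)-X(z)|^2\le Cd$ for all $z$. If $|z|_\infty\le R/4$, the two stochastic integrals differ only through values of $\chi$ at distance at least $R/4$ from the origin, so the bound improves to $Cde^{-R}$. Finally,
\[
\int\omega^{-1}=\pi^2\lambda,\qquad\int_{|z|_\infty>R/4}\omega^{-1}\le C\lambda e^{-aR/4}\le C\lambda\Lambda^{-4}.
\]
Altogether, $\E|X'(0)-X(0)|^2+\E\|X'-X\|_-^2\le Cd\lambda\Lambda^{-4}$. The claim follows from \eqref{point}.
\end{proof}

The next lemma replaces the integral in $F$ by a sum. It uses convexity instead of a quadrature estimate, which is why $N$ depends on $M$ and $B$ only logarithmically.

\begin{lemma}\label{grid}
$\E\|u_N-\psi\|^2\le C\eps^2d/C_0$.
\end{lemma}

\begin{proof}
We use the Fej\'er--Korovkin kernel. Let $c_j=\sqrt{2/D}\sin(\pi j/D)$ for $0\le j\le D$, and $c_j=0$ otherwise. Then $\sum c_j^2=1$ and $\sum(c_{j+1}-c_j)^2=4\sin^2(\pi/2D)$. The function $\beta_1(t)=|\sum_jc_je^{2\pi\mathrm ijt}|^2$ is nonnegative and has degree less than $D$. Its Fourier coefficients lie in $[0,1]$ and satisfy
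\[
1-\hat\beta_1(n)=\frac12\sum_j(c_{j+n}-c_j)^2\le\frac{\pi^2n^2}{2D^2}.
\]
Put $\beta(z)=R^{-2}\beta_1(z^{(1)}/R)\beta_1(z^{(2)}/R)$, and let $\mathcal J$ be periodic convolution with $\beta$. On $E$, it is a Fourier multiplier with values in $[1-\delta,1]$, where
\[
\delta=\frac{\pi^2P^2R^2}{2D^2}\le\frac{\pi^2\eps^2}{2C_0^2K}\le1 .
\]
For $u\in E$, the function $z'\mapsto\beta(z-z')u(z')$ has degree less than $D+PR\le2D$ in each variable. The grid therefore integrates it exactly:
\[
\mathcal Ju(z)=\frac{R^2}N\sum_j\beta(z-z_j)u(z_j),\qquad\frac{R^2}N\sum_j\beta(z-z_j)=1 .
\]
Jensen's inequality, $W_\Lambda\le W$ and $\int_\T\beta=1$ now give
\[
\int_\T W_\Lambda(\mathcal Ju)\le\frac{R^2}N\sum_jW(u(z_j)).
\]
Also, $\|\mathcal Ju_N-Z\|\le\|u_N-Z\|+\delta\|Z\|$. With \eqref{norms}, these two inequalities yield
\[
F(\mathcal Ju_N)\le F_N(u_N)+\tfrac32\delta\|Z\|^2\le F_N(\psi)+\tfrac32\delta\|Z\|^2 .
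\]
Since $F$ is $1$-strongly convex with minimizer $\psi$,
\[
\tfrac12\|\mathcal Ju_N-\psi\|^2\le F_N(\psi)-F(\psi)+\tfrac32\delta\|Z\|^2 .
\]
The law of $Z$ is invariant under translations, and hence so is the law of $\psi$. By \eqref{moreau}, \eqref{sup} and \eqref{norms},
\[
\E[F_N(\psi)-F(\psi)]=R^2\,\E(W-W_\Lambda)(\psi(0))\le\frac{CR^2\Gamma^2(dK)^p}\Lambda\le\frac{C\eps^2}{C_0}.
\]
The last step uses $R^2K^p\le C\sqrt\Lambda$ and \eqref{param}. It remains to note that $\|u_N-\mathcal Ju_N\|\le\delta\|Z\|$ and that $\delta\,\E\|Z\|^2=\delta dK\le C\eps^2d/C_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmW}}\label{pfW}

The following is the main result of \cite{KG}. Let a convex function on a finite-dimensional Euclidean space have an $L$-Lipschitz $p$-th derivative and a minimizer within distance $r$ of a given point. Then a point whose value is within $\eta$ of the minimum can be found with at most
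\[
C\bigl((Lr^{p+1}/\eta)^{2/(3p+1)}+1\bigr)
\]
evaluations of the function and its first $p$ derivatives.

By \ref{h2} and \eqref{sup}, the $p$-th derivative of $F_N$ is Lipschitz with constant $L=2^{(p+1)/2}R^2M$. One evaluation of $F_N$ and its derivatives takes one round of $N$ queries.

If $\|Z\|>r_0:=2\sqrt{dK}$, the algorithm returns $Y=0$. Otherwise $u_N$ is within $r_0$ of the origin, by \eqref{norms}. Suppose that a point within $r_i=2^{-i}r_0$ of $u_N$ is known. We run the method of \cite{KG} from it with $\eta=r_i^2/8$. As $F_N$ is $1$-strongly convex, the result is within $r_{i+1}$ of $u_N$. We stop at a point $u$ with $\|u-u_N\|\le\eps\sqrt d/10$ and return $Y=u(0)$.

Since $p\ge2$, the costs of the stages form a geometric series, apart from the constant terms. The number of rounds is therefore at most
\[
C\Bigl(\bigl(R^2M(dK)^{(p-1)/2}\bigr)^{2/(3p+1)}+\log(2K/\eps)\Bigr).
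\]

For the error, the $\chi^2$ tail bound gives $\mathbb P(\|Z\|>r_0)\le e^{-0.8dK}$. Using \eqref{sup}, \eqref{norms}, the Cauchy--Schwarz inequality and $K\ge32\lambda$,
\[
\E|Y-u_N(0)|^2\le\eps^2d/50+CdKe^{-0.4dK}\le\eps^2d/50+C/\Lambda .
\]
We now pass from $Y$ to $u_N(0)$, then to $\psi(0)$, then to $\phi(0)$, and finally to $\pi$. Lemmas \ref{grid} and \ref{periodic}, Proposition \ref{reduction} and Lemma \ref{trunc} give
\[
W_2(\mathcal L(Y),\pi)\le\bigl(50^{-1/2}+CC_0^{-1/2}\bigr)\eps\sqrt d .
\]
Fix $C_0$ so that the bracket is at most $1$. Then $\lambda\le C\ell$ and $N\le C\ell^8\eps^{-2}$. Finally, $R^2K^{(p-1)/2}\le C\ell^{2p+1}$ and $(4p+2)/(3p+1)\le3/2$, which proves \eqref{rounds}. \qed

\subsection{Proof of Theorem \ref{thmTV}}

Let $\nu_\sigma=\mathcal N(0,\sigma^2I_d)$. For a shift $h\in\R^d$,
\[
\TV(\nu_\sigma(\cdot-h),\nu_\sigma)\le\frac{|h|}{2\sigma},\qquad\TV(\pi(\cdot-h),\pi)\le\frac{|h|}2\int|\nabla U|\,d\pi .
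\]
By Lemma \ref{trunc}, $\int|\nabla U|\,d\pi\le C\Gamma d^{p/2}$. Hence, for every probability measure $\mu$,
\[
\TV(\mu*\nu_\sigma,\pi)\le\frac{W_2(\mu,\pi)}{2\sigma}+C\sigma\Gamma d^{(p+1)/2}.
\]
Choose $\sigma=c\eps\Gamma^{-1}d^{-(p+1)/2}\le1$ so that the second term is at most $\eps/2$. Apply Theorem \ref{thmW} with accuracy $\eps'=\sigma\eps/\sqrt d$, and add an independent $\nu_\sigma$ vector to the output. The total variation error is at most $\eps$. The bounds on the rounds and the queries follow, since $\log(2\Gamma d/\eps')\le C\ell$. \qed

\section{Lower bound}\label{lower}

\subsection{The hard potentials}

Fix a smooth convex function $\Psi$ that vanishes on $(-\infty,1]$ and equals $t-3/2$ on $[2,\infty)$. Then $0\le\Psi'\le1$ and $\Psi(t)\ge\max\{0,t-3/2\}$. For an integer $T$ with $2\le T\le d/2$, put
\[
b=\frac14\sqrt{\frac dT},\qquad w=\frac b{200T},\qquad J=\frac{20d}b,\qquad L=3J\sqrt T,\qquad s=2L\sqrt d .
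\]
Given orthonormal vectors $\theta_1,\dots,\theta_T\in\R^d$, define
\[
g(x)=\sqrt{d+|x|^2}-\sqrt d,\qquad y_0(x)=\frac{g(x)}{4\sqrt T},\qquad y_i(x)=\theta_i\cdot x\quad(1\le i\le T).
\]
For $1\le t\le T$, let
\begin{equation}\label{hard}
f_t=Jw\sum_{i=0}^{t-1}\Psi\Bigl(\frac{y_i-y_{i+1}}w\Bigr),\qquad
U_t=\frac{|x|^2}2+f_t+s\,\Psi\Bigl(\frac{2Lg-f_t}s\Bigr).
\end{equation}
The target potential is $U=U_T$. Note that $U_t$ involves only $\theta_1,\dots,\theta_t$.

\begin{lemma}\label{hardlem}
The potential $U$ is $C^\infty$ and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It satisfies \ref{h1}, and \ref{h3} with $B=1$.
\item $|\nabla^{p+1}U|\le CT^{(3p+1)/2}d^{-(p-1)/2}$ and $|\nabla^2U|\le CT^2$.
\item If $|x|>6\sqrt d$, or if $|\theta_i\cdot x|<w/2$ for all $i\ge t$, then $U=U_t$ near $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f_t$ is convex, because $y_0$ is convex and $\Psi$ is convex and nondecreasing. The map $(\alpha,\alpha')\mapsto\alpha+s\Psi((\alpha'-\alpha)/s)$ is convex and nondecreasing in each argument. Hence $U-|x|^2/2$ is convex. It vanishes near the origin, which proves (i).

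In Appendix \ref{appC} we show that, for every $j\ge2$ and with $C_j$ depending only on $j$,
\begin{equation}\label{hardder}
\bigl|\nabla^j(U-|x|^2/2)\bigr|\le C_jJw^{1-j}.
\end{equation}
Substituting the values of $J$ and $w$ gives (ii).

For (iii), orthonormality gives $|\nabla f_t|\le J(\frac1{4\sqrt T}+2\sqrt T)\le L$. Since $f_t(0)=0$, we have $f_t(x)\le L|x|$. If $|x|>6\sqrt d$, then
\[
2Lg-f_t\ge L(|x|-2\sqrt d)\ge2s ,
\]
so $U_t=|x|^2/2+2Lg-3s/2$ for every $t$. In the other case, the terms with $i\ge t$ in $f_T$ vanish near $x$.
\end{proof}

Although all the $y_i$ vanish at the mode, they are all large under $\pi$.

\begin{lemma}\label{mass}
If $w\ge3$, then $\pi\bigl(\min_{1\le i\le T}y_i\le b/20\bigr)\le4e^{-d/6}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the standard Gaussian measure and $\tilde U=U-|x|^2/2$. Then $\tilde U\ge f_T\ge0$ and $d\pi\propto e^{-\tilde U}d\nu$.

Consider the event that $y_i\in[b,b+w]$ for $1\le i\le T$, and that the component of $x$ orthogonal to the $\theta_i$ has squared norm at most $d$. On this event $|x|^2\le4Tb^2+d\le2d$, so $g\le\sqrt d$. Hence $y_0\le b$ and $2Lg\le s$, and therefore $\tilde U=0$. The median of a $\chi^2$ variable is below its mean, so
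\[
\int e^{-\tilde U}d\nu\ge\frac12\Bigl(\frac w{\sqrt{2\pi}}e^{-2b^2}\Bigr)^T\ge\frac12e^{-d/8}.
\]
The $\chi^2$ lower tail bound gives $\nu(|x|\le\sqrt d/2)\le(e^{3/8}/2)^d\le e^{-0.3d}$. If $|x|>\sqrt d/2$, then $y_0\ge0.11\,b$. If in addition $y_i\le b/20$ for some $i\ge1$, then
\[
\tilde U\ge J\sum_{j<i}\Bigl(y_j-y_{j+1}-\frac{3w}2\Bigr)\ge J\Bigl(0.06\,b-\frac32Tw\Bigr)\ge\frac{Jb}{20}=d .
\]
The probability in question is thus at most $2e^{d/8}(e^{-0.3d}+e^{-d})\le4e^{-d/6}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmL}}

For a small constant $c_1>0$, let
\[
T=\Bigl\lfloor c_1\min\bigl\{A^{2/(3p+1)},(d/\log(2dQ))^{1/3}\bigr\}\Bigr\rfloor .
\]
It suffices to show that $n>\lfloor T/2\rfloor$ whenever $T\ge2$, for then the theorem holds with $c=c_1/2$. Since $w^2=d/(640000\,T^3)$, we can choose $c_1$ so that $T\ge2$ implies
\[
T\le d/2,\qquad w\ge3,\qquad4e^{-d/6}\le0.01,\qquad2QT^2e^{-w^2/576}\le0.01 .
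\]
By Lemma \ref{hardlem}(ii), we can also ensure that $U$ satisfies \ref{h2}.

Suppose that the algorithm stops within $n_0=\lfloor T/2\rfloor$ rounds. Draw $\theta_1,\dots,\theta_T$ as a uniformly random orthonormal system, independently of the algorithm's random seed. Consider an auxiliary run, with the same seed, in which round $t$ is answered using $U_t$.

In the auxiliary run, a query $x$ of round $t$ is a function of the seed and of $\theta_1,\dots,\theta_{t-1}$. Given these, each $\theta_i$ with $i\ge t$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. For $|x|\le6\sqrt d$, concentration on the sphere gives
\[
\mathbb P\bigl(|\theta_i\cdot x|\ge w/2\bigr)\le2\exp\Bigl(-\frac{(d/2)(w/2)^2}{2|x|^2}\Bigr)\le2e^{-w^2/576}.
\]
By a union bound and Lemma \ref{hardlem}(iii), with probability at least $0.99$ every answer in the auxiliary run is also the answer for $U$. On this event the two runs coincide, by induction on the rounds.

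The output of the auxiliary run depends only on the seed and on $\theta_1,\dots,\theta_{n_0}$. Given these, the unit vector
\[
\bar\theta=(T-n_0)^{-1/2}\sum_{i>n_0}\theta_i
\]
has a symmetric law. Therefore $\mathbb P(\bar\theta\cdot Y\le0)\ge0.49$ for the true output $Y$, and the same inequality holds for some fixed choice of the $\theta_i$. For this choice, Lemma \ref{mass} shows that, with $\pi$-probability at least $0.99$,
\[
\bar\theta\cdot x\ge\sqrt{T/2}\cdot b/20\ge\sqrt d/120 .
\]
Hence $\TV(\mathcal L(Y),\pi)\ge0.48$. Moreover, under any coupling of $\mathcal L(Y)$ and $\pi$, the two points are at distance at least $\sqrt d/120$ with probability at least $0.48$. So $W_2(\mathcal L(Y),\pi)>\sqrt d/200$. This contradicts the hypothesis. \qed

\appendix

\section{Proof of inequalities \eqref{garding}}\label{appA}

The weight $\omega$ is the average of $e^{\zeta\cdot z}$ over the four vectors $\zeta=(\pm a,\pm a)$. Fix one of them and put $y=e^{\zeta\cdot z/2}v$. Then $e^{\zeta\cdot z/2}Sv$ is the convolution of $y$ with $k(z)e^{\zeta\cdot z/2}$. The Fourier transform of this kernel is
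\[
\mu(q)=\exp\Bigl(\frac{|\zeta|^2}{16\pi}-\pi|q|^2-\frac{\mathrm i}2\,\zeta\cdot q\Bigr).
\]
As $|\zeta|^2=2/\lambda\le2$, we have $|\mu|\le2$. If $|\zeta\cdot q|\le\pi$, then $\operatorname{Re}\mu(q)\ge0$. Otherwise $|q|^2\ge\pi^2\lambda/2$, and then $|\mu(q)|\le2\Lambda^{-\pi^3/2}\le(2\Lambda)^{-1}$. Plancherel's identity gives both inequalities for the weight $e^{\zeta\cdot z}$. Averaging over $\zeta$ gives them in $L^2_+$.

The norm bound in $L^2_-$ follows by duality. For the second inequality, write $v=\omega y$. Then $\|v\|_-=\|y\|_+$, and by the symmetry of $S$,
\[
\langle v,Sv\rangle_-=\int y\cdot S(\omega y)=\langle y,Sy\rangle_+ .
\]

\section{Proof of identity \eqref{shift}}\label{appB}

Let $F_n$ and $F_n'$ be the symmetric kernels in the Wiener chaos expansions of $F$ and $F'$. Let $\tau_th=h(\cdot-te)$. Then
\[
\E\bigl[F(\xi(\cdot+te))F'(\xi)\bigr]=\sum_{n\ge0}n!\,\langle\tau_t^{\otimes n}F_n,F_n'\rangle .
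\]
Write $\partial_e^{(1)}$ for the derivative in the first variable. By the symmetry of the kernels, the $n$-th term has derivative $-n\,n!\,\langle\tau_t^{\otimes n}\partial_e^{(1)}F_n,F_n'\rangle$. The chaos expansion of $\mathrm D$ \cite[Section 1.2]{Nua} gives
\[
\sum_nn\,n!\,\|\partial_e^{(1)}F_n\|^2=\E\|\partial_e\mathrm DF\|^2,\qquad\sum_nn\,n!\,\|F_n'\|^2=\E\|\mathrm DF'\|^2 .
\]
By the Cauchy--Schwarz inequality, the differentiated series converges uniformly in $t$. At $t=0$, its sum is $-\E\langle\partial_e\mathrm DF,\mathrm DF'\rangle$.

\section{Proof of inequality \eqref{hardder}}\label{appC}

By polarization, the norm of a symmetric $j$-tensor is controlled, up to a factor $C_j$, by its values on the diagonal. The derivatives of $\sqrt{1+|x|^2}$ of each order $j\ge1$ are bounded independently of the dimension. Hence $|\nabla^jg|\le C_jd^{(1-j)/2}$. Since $w/\sqrt d=1/(800\,T^{3/2})$,
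\begin{equation}\label{scales}
w\le\sqrt d,\qquad Jw\le s,\qquad Ld^{(1-j)/2}\le3Jw^{1-j}\quad(j\ge2).
\end{equation}

Fix $j\ge2$. The terms of $f_T$ with $i\ge1$ have linear arguments. The $j$-th derivative of their sum along a unit vector $x'$ is at most
\[
C_jJw^{1-j}\sum_i|(\theta_i-\theta_{i+1})\cdot x'|^j\le C_j2^jJw^{1-j}.
\]
In the term with $i=0$, the $r$-th derivative of $(y_0-y_1)/w$ is at most $C_rw^{-r}$ for every $r\ge1$. Fa\`a di Bruno's formula bounds the $j$-th derivative of this term by $C_jJw^{1-j}$. Thus $|\nabla^jf_T|\le C_jJw^{1-j}$.

Now put $h=(2Lg-f_T)/s$. By \eqref{scales},
\[
|\nabla h|\le\frac{3}{2\sqrt d}\le\frac3{2w},\qquad|\nabla^rh|\le\frac{C_rJw^{1-r}}s\le C_rw^{-r}\quad(r\ge2).
\]
The $j$-th derivative of $s\Psi(h)$ is a sum of terms bounded by $C_js\prod_i|\nabla^{r_i}h|$, where $r_i\ge1$ and $\sum_ir_i=j$. If some $r_i\ge2$, the term is at most $C_jJw^{1-r_i}w^{-(j-r_i)}=C_jJw^{1-j}$. If every $r_i=1$, it is at most $C_jsd^{-j/2}=2C_jLd^{(1-j)/2}$, and \eqref{scales} gives the same bound.

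\end{document}
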